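\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cN}{\mathcal{N}}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Continuous functions on limits of countable F-systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
	We prove that $C(K)$ has an equivalent pointwise lower semicontinuous locally uniformly rotund (LUR) norm for every Fedorchuk compact $K$ of countable spectral height, with no decomposability assumption. More generally, such a norm exists whenever the complement of the diagonal in $K^2$ is weakly $\theta$-refinable. This condition passes from the fibers of a countable F-system to its limit. It also holds for all descriptive compacta, which answers a question of Haydon. In contrast, LUR renormability itself does not pass from the fibers to the limit: we construct an F-decomposable system of length $\omega$ with LUR renormable fibers and a scattered limit $X$ such that $C(X)$ has no equivalent Kadec norm. The space $C(X)$ nevertheless has a countable cover by sets of small local diameter, so $\sigma$-fragmentable Banach spaces need not be Kadec renormable.
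\end{abstract}

\section{Introduction}

Fully closed mappings go back to the work of V. V. Fedorchuk \cite{fed69} in dimension theory. Iterating them along well-ordered inverse systems has become a standard way of producing compact spaces with prescribed properties; see the survey \cite{fedFC}. All compacta in this paper are Hausdorff, and for them the notion takes the following form (\cite[II.1.6]{fedFC}).

\begin{definition}
	A continuous surjection $\pi: X \to Y$ between compacta is \emph{fully closed} if $\pi(A) \cap \pi(A')$ is finite whenever $A, A' \subset X$ are closed and disjoint.
\end{definition}

The class of compacta obtained by iterating such mappings with metrizable fibers was singled out by Ivanov \cite{ivanov}. We follow the terminology of \cite{manev25}.

\begin{definition}
	An \emph{F-system} of length $\gamma$ is a continuous well-ordered inverse system of compacta $S = \{X_\alpha, \pi^\beta_\alpha, \alpha, \beta \in \gamma\}$ in which $X_0$ is a point and every $\pi^{\alpha+1}_\alpha$ is fully closed. The fibers of the mappings $\pi^{\alpha+1}_\alpha$ will be called the \emph{fibers of $S$}. The system is \emph{F-decomposable} if every $\pi^\beta_\alpha$ is fully closed.

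	A \emph{Fedorchuk compact} is the limit of an F-system with metrizable fibers, and the least length of such a system is its \emph{spectral height}. If the system can be taken F-decomposable, the limit is an \emph{$\mathrm{F}_d$-compact}.
\end{definition}

The double arrow space and the lexicographic cubes $[0,1]^\alpha_{lex}$ are familiar examples. Compositions of fully closed mappings need not be fully closed (\cite[II.1.12]{fedFC}), so an F-system need not be F-decomposable.

Our concern is with renormings of the spaces of real continuous functions on such limits. A norm is \emph{locally uniformly rotund} (\emph{LUR}) if $\|x_n - x\| \to 0$ whenever $\|x_n\| = \|x\| = 1$ and $\|x_n + x\| \to 2$. It is \emph{Kadec} if the weak and norm topologies agree on its unit sphere, and \emph{Kadec--Klee} if $x_n \to x$ weakly and $\|x_n\| \to \|x\|$ together imply $\|x_n - x\| \to 0$. LUR norms are Kadec, and Kadec norms are Kadec--Klee. We write $\tau_p$ for the pointwise topology and lsc for lower semicontinuous.

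It is known that $C(K)$ is LUR renormable when $K$ is a Valdivia compact (see \cite[Chapter VII]{dgz}), a scattered compact of countable height (\cite{hay-rog}) or a Namioka--Phelps compact (\cite{haydon08}). The last two classes consist of descriptive compacta, and Haydon \cite[Section 2]{haydon08} left open the case of a general descriptive compact. By \cite{hjnr00}, $C([0,1]^\alpha_{lex})$ is LUR renormable exactly when $\alpha < \omega_1$. For Fedorchuk compacta, a $\tau_p$-lsc LUR norm was obtained by Gul'ko, Ivanov, Shulikina and Troyanski \cite{gist} for spectral height $3$, and by Manev \cite{manev24} for finite spectral height. In \cite{manev25} Manev treated $\mathrm{F}_d$-compacta of countable spectral height. Two questions were posed in \cite[Section 5]{manev24}:
\begin{enumerate}[(Q1)]
	\item Is there an equivalent $\tau_p$-lsc LUR norm on $C(X)$ for every Fedorchuk compact $X$ of countable spectral height?
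	\item Let $X$ be the limit of an F-system of countable length such that $C(F)$ is LUR renormable for each fiber $F$. Must $C(X)$ be LUR renormable?
\end{enumerate}

In Section \ref{sect_main} we answer (Q1) in the affirmative. The fibers need not even be metrizable: it is enough that they be descriptive (Theorem \ref{main_thm}). In particular, Haydon's question also has a positive answer. The proof has two independent parts. In Section \ref{sect_top} we show that a covering property of the complement of the diagonal passes from the fibers of a countable F-system to its limit. Theorem \ref{criterion} then shows that this property suffices for the renorming.

In Section \ref{sect_example} we answer (Q2) in the negative, already for F-decomposable systems of length $\omega$ (Theorem \ref{example}). The resulting space $C(X)$ has a countable cover by sets of small local diameter, but no equivalent Kadec--Klee norm. This disproves the conjecture that $\sigma$-fragmentable Banach spaces are Kadec renormable (see the introduction of \cite{haydon_trees}). It also settles the corresponding question for covers by sets of small local diameter (see \cite{raja_kadec} and the introduction of \cite{bkt}). No additional set-theoretic axioms are used.

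\section{Preliminaries}

Given a continuous surjection $\varphi: K \to Y$ between compacta, we regard $C(Y)$ as a subspace of $C(K)$ by composing with $\varphi$. The distance to this subspace is given by a classical formula.

\begin{proposition}[see \cite{holmes} or {\cite[Proposition 2.1]{manev25}}] \label{distance}
	For every $f \in C(K)$ we have $\dist(f, C(Y)) = \frac12 \sup\{\osc_{\varphi^{-1}(y)} f: y \in Y\}$.
\end{proposition}

All our norms will come from the following characterization of Molt\'o, Orihuela and Troyanski.

\begin{theorem}[\cite{mot97}; see also \cite{raja_lur, motv}] \label{LUR_char}
	Let $F$ be a norming subspace of the dual of a Banach space $E$. The following are equivalent:
	\begin{enumerate}[(1)]
		\item $E$ has an equivalent $\sigma(E,F)$-lsc LUR norm.
		\item For each $\epsilon > 0$, $E$ is a union of sets $E_n$, $n \in \N$, such that every point of $E_n$ lies in a $\sigma(E,F)$-open halfspace $H$ with $\diam(E_n \cap H) < \epsilon$.
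	\end{enumerate}
\end{theorem}

We use it with $E = C(K)$ and $F$ the span of the evaluations. Replacing the halfspaces in (2) by $\tau_p$-open sets gives a weaker property, introduced in \cite{jnr92}: one says that $(C(K), \tau_p)$ has a \emph{countable cover by sets of small local diameter}. This implies the same property for the weak topology, and hence $\sigma$-fragmentability.

The next result is needed only in Section \ref{sect_example}.

\begin{theorem}[\cite{manev24}] \label{one_step}
	Let $\pi: K \to Y$ be a fully closed mapping between compacta. If $C(Y)$ and all the spaces $C(\pi^{-1}(y))$ have equivalent $\tau_p$-lsc LUR norms, then so does $C(K)$.
\end{theorem}

Finally, a family $\cN$ of subsets of a topological space is \emph{isolated} if every point of every $N \in \cN$ has a neighborhood that meets no other member of $\cN$. A countable union of isolated families is \emph{$\sigma$-isolated}. A compact space is \emph{descriptive} if it has a $\sigma$-isolated network, that is, a $\sigma$-isolated family such that every open set is a union of some of its members. Metrizable, Eberlein, Gul'ko and Namioka--Phelps compacta are descriptive, as are scattered compacta of countable height (see \cite{raja03, oncina-raja}).

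\section{F-systems and the complement of the diagonal} \label{sect_top}

For a compact space $K$, let $\Delta_K$ denote the diagonal of $K^2$. We call a subset of $K^2$ \emph{off-diagonal} if its closure is disjoint from $\Delta_K$.

\begin{definition}
	A compact space $K$ has \emph{property} (I) if $K^2 \setminus \Delta_K$ is the union of a $\sigma$-isolated family of off-diagonal sets.
\end{definition}

\begin{remark}
	The closure of an off-diagonal set is a compact subset of the locally compact space $K^2 \setminus \Delta_K$. Hence (I) holds if and only if every open cover of $K^2 \setminus \Delta_K$ has a $\sigma$-isolated refinement, which is one of the standard forms of weak $\theta$-refinability (see \cite{bennett-lutzer}). We shall not use this reformulation. Other covering properties of $K^2 \setminus \Delta_K$ were used by Gruenhage \cite{gruenhage} to characterize Eberlein and Corson compacta.
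\end{remark}

\begin{proposition} \label{descr}
	Every descriptive compact has property \textup{(I)}.
\end{proposition}

\begin{proof}
	Let $\bigcup_n \cN_n$ be a network with each $\cN_n$ isolated. For all $n$ and $m$ the family
	\begin{equation*}
		\{N \times N': \; N \in \cN_n, \; N' \in \cN_m, \; \overline{N} \cap \overline{N'} = \emptyset\}
	\end{equation*}
	is isolated and consists of off-diagonal sets. Distinct points have disjoint closed neighborhoods, so these families cover the complement of the diagonal.
\end{proof}

The next proposition is the only point in the proof of the positive results where full closedness is used.

\begin{proposition} \label{stability}
	Let $S = \{X_\alpha, \pi^\beta_\alpha, \alpha, \beta \in \gamma\}$ be an F-system with $\gamma < \omega_1$. If all fibers of $S$ have property \textup{(I)}, then so does its limit $X$.
\end{proposition}

\begin{proof}
	Fix $\alpha$ with $\alpha + 1 \in \gamma$ and write $\pi := \pi^{\alpha+1}_\alpha$. For $z \in X_\alpha$ put $Y_z := \pi^{-1}(z)$, and choose isolated families $\cN_{z,n}$, $n \in \N$, of off-diagonal subsets of $Y_z^2$ which together cover $Y_z^2 \setminus \Delta_{Y_z}$. Since $Y_z$ is closed, their members are off-diagonal in $X_{\alpha+1}^2$.

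	We check that $\cN^\alpha_n := \bigcup_{z \in X_\alpha} \cN_{z,n}$ is isolated. Let $(y,y') \in N \in \cN_{z,n}$, and let $A$ and $A'$ be disjoint closed neighborhoods of $y$ and $y'$ in $X_{\alpha+1}$. If $A \times A'$ meets $Y_w^2$, then $w$ belongs to the finite set $\pi(A) \cap \pi(A')$. Removing finitely many closed sets $Y_w^2$, $w \neq z$, we obtain a neighborhood of $(y,y')$ that meets no $Y_w^2$ with $w \neq z$. Since $\cN_{z,n}$ is isolated, a smaller neighborhood meets no member of $\cN^\alpha_n$ other than $N$.

	Let $\pi_\beta: X \to X_\beta$ be the limit mappings. The preimages under $\pi_{\alpha+1} \times \pi_{\alpha+1}$ of the members of $\cN^\alpha_n$ form an isolated family of off-diagonal subsets of $X^2$. As $\alpha$ and $n$ vary, we obtain countably many such families. To see that they cover $X^2 \setminus \Delta_X$, let $x \neq x'$ and take the least $\beta$ with $\pi_\beta(x) \neq \pi_\beta(x')$. Since $X_0$ is a point and $S$ is continuous, $\beta = \alpha + 1$ for some $\alpha$. Thus $\pi_\beta(x)$ and $\pi_\beta(x')$ are distinct points of one fiber of $\pi^{\alpha+1}_\alpha$, and the pair lies in a member of some $\cN^\alpha_n$.
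\end{proof}

\subsection{Construction} \label{constr}

Let $K$ have property (I), witnessed by isolated families $\cN_n$, $n \in \N$. We describe a rule that picks out a part of any nonempty compact subset of $K^2 \setminus \Delta_K$. It is modeled on \cite[Section 3]{haydon08}, and in particular on Lemma 3.3 there. Haydon applies his rule in $K$, to the sets on which a function is maximal or minimal, and needs a metric to keep the selected pieces apart. Working in $K^2$ will make the metric unnecessary.

Let $F_n$ be the closure of $\bigcup \cN_n$ in $K^2$. For $N \in \cN_n$ put
\begin{equation*}
	\widetilde{N} := F_n \setminus \overline{\textstyle\bigcup (\cN_n \setminus \{N\})}.
\end{equation*}
Then $N \subset \widetilde{N} \subset \overline{N}$, and the sets $\widetilde{N}$ are pairwise disjoint. Replacing $N$ by $\widetilde{N}$, we may therefore assume that $\cN_n$ consists of pairwise disjoint, relatively open subsets of $F_n$. The set $C_n := F_n \setminus \bigcup \cN_n$ is then closed.

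Let $B \subset K^2 \setminus \Delta_K$ be nonempty and compact. Start with $P_0 := K^2$, and given $P_n$ proceed as follows:
\begin{itemize}[noitemsep]
	\item if $B \cap P_n \cap C_n \neq \emptyset$, put $P_{n+1} := P_n \cap C_n$;
	\item if $B \cap P_n \cap F_n = \emptyset$, put $P_{n+1} := P_n$;
	\item otherwise stop, and put $n(B) := n$ and $Q(B) := P_n \cap F_n$.
\end{itemize}

\begin{lemma} \label{selection}
	The procedure stops for every $B$. Moreover:
	\begin{enumerate}[(a)]
		\item The pair $(n(B), Q(B))$ takes only countably many values. \label{sel_a}
		\item $Q(B)$ is a closed subset of $F_{n(B)}$, and $\emptyset \neq B \cap Q(B) \subset \bigcup \cN_{n(B)}$. \label{sel_b}
		\item If $B_0 \supset B_1 \supset \dots$ are nonempty compact subsets of $K^2 \setminus \Delta_K$ with intersection $B$, then $Q(B_j) = Q(B)$ for all large $j$. \label{sel_c}
	\end{enumerate}
\end{lemma}

\begin{proof}
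	If the procedure never stops, the nonempty compact sets $B \cap P_n$ decrease, so they have a common point $w$. For some $n$ we have $w \in \bigcup \cN_n = F_n \setminus C_n$. The first case did not occur at step $n$, because $w \in P_{n+1} \setminus C_n$. Neither did the second, because $w \in B \cap P_n \cap F_n$. This is a contradiction.

	Each $Q(B)$ is a finite intersection of sets $F_n$ and $C_n$, which gives \ref{sel_a}. Part \ref{sel_b} restates the stopping condition. For \ref{sel_c}, note that the procedure for $B$ depends only on whether $B$ meets each of finitely many closed sets. By compactness, for large $j$ the set $B_j$ meets exactly the same ones among them as $B$ does.
\end{proof}

\section{Slicely constant mappings} \label{sect_slices}

The three lemmas of this section are variants of standard tools of the nonlinear transfer technique of \cite{motv}, and the first two reflect Deville's lemma \cite[Lemma VII.1.1]{dgz}. We prove them in the form that we need.

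Fix a compact space $K$. An \emph{affine functional} on $C(K)$ will mean a function of the form $a(f) = c_0 + \sum_{j=1}^m c_j f(x_j)$ with $c_j \in \R$ and $x_j \in K$. A \emph{halfspace} is a set of the form $\{a > 0\}$. We allow $C(K)$ itself as a halfspace, which makes no difference in Theorem \ref{LUR_char}.

\begin{definition}
	A mapping $\Phi$ from $D \subset C(K)$ into an arbitrary set is \emph{slicely constant} if each $f \in D$ lies in a halfspace $H$ such that $\Phi$ is constant on $D \cap H$. It is \emph{$\sigma$-slicely constant} if $D$ is a countable union of sets on each of which $\Phi$ is slicely constant.
\end{definition}

Both properties pass to restrictions and to mappings of the form $\Theta \circ \Phi$. To verify the second one, we may always split $D$ into countably many parts and treat them separately.

\begin{lemma} \label{composition}
	Let $\Phi$ and $\Psi$ be defined on $D \subset C(K)$. Suppose that $\Phi$ is $\sigma$-slicely constant and that $\Psi$ is $\sigma$-slicely constant on each set $\Phi^{-1}(i)$. Then $f \mapsto (\Phi(f), \Psi(f))$ is $\sigma$-slicely constant.
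\end{lemma}

\begin{proof}
	Write $\Phi^{-1}(i) = \bigcup_n D_{i,n}$ with $\Psi$ slicely constant on each $D_{i,n}$. Passing to the sets $\bigcup_i D_{i,n}$ and splitting further, we may assume that $D$ is bounded, that $\Phi$ is slicely constant, and that $\Psi$ is slicely constant on each $\Phi^{-1}(i)$.

	Let $\mathcal{A}_i$ be the set of affine functionals $a$ with $|a| \leq 1$ on $D$ and $a \leq 0$ on $D \setminus \Phi^{-1}(i)$. For $f \in D$ put
	\begin{equation*}
		\rho(f) := \sup\{a(f): a \in \mathcal{A}_{\Phi(f)}\} \in (0,1].
	\end{equation*}
	Choose also an affine functional $b_f$ such that $|b_f| \leq 1$ on $D$, $b_f(f) > 0$, and $b_f(g) \leq 0$ whenever $\Phi(g) = \Phi(f)$ and $\Psi(g) \neq \Psi(f)$. We can cover $D$ by countably many sets $D'$, for each of which there is $\delta > 0$ with
	\begin{equation*}
		\rho(f) > \delta, \qquad b_f(f) > \delta, \qquad |\rho(f) - \rho(g)| < \frac{\delta^2}{2} \qquad (f, g \in D').
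	\end{equation*}

	Given $f \in D'$, pick $a \in \mathcal{A}_{\Phi(f)}$ with $a(f) > \rho(f) - \delta^2/2$ and put $\ell := a + \delta b_f$. The halfspace $H := \{\ell > \rho(f) + \delta^2/2\}$ contains $f$. Let $g \in D'$. If $\Phi(g) \neq \Phi(f)$, then $\ell(g) \leq \delta < \rho(f)$. If $\Phi(g) = \Phi(f)$ and $\Psi(g) \neq \Psi(f)$, then $\ell(g) \leq \rho(g) < \rho(f) + \delta^2/2$. In both cases $g \notin H$.
\end{proof}

\begin{lemma} \label{finite_sets}
	Let $(p_i)_{i \in I}$ be real functions on $C(K)$, each of which is a supremum of affine functionals. Let $\epsilon > 0$ and $D \subset C(K)$. Suppose that for each $f \in D$ there is $\eta > 0$ such that $\{i: p_i(f) > \epsilon - \eta\}$ is finite. Then $M(f) := \{i: p_i(f) \geq \epsilon\}$ defines a $\sigma$-slicely constant mapping on $D$.
\end{lemma}

\begin{proof}
	Put $s(f) := \sum_{i \in M(f)} p_i(f)$. After splitting $D$, we may assume that all the sets $M(f)$ have the same size and that there is a single $\eta > 0$ with
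	\begin{equation*}
		p_i(f) \leq \epsilon - \eta \quad (i \notin M(f)), \qquad |s(f) - s(g)| < \frac{\eta}{2}
	\end{equation*}
	for all $f, g \in D$. Given $f \in D$, choose an affine functional $a \leq \sum_{i \in M(f)} p_i$ with $a(f) > s(f) - \eta/2$. Let $g \in D$ with $M(g) \neq M(f)$. The sets $M(f) \setminus M(g)$ and $M(g) \setminus M(f)$ are nonempty and of equal size, so
	\begin{equation*}
		a(g) \leq \sum_{i \in M(f)} p_i(g) \leq s(g) - \eta < s(f) - \frac{\eta}{2}.
	\end{equation*}
	Thus $M$ is constant on $D \cap \{a > s(f) - \eta/2\}$.
\end{proof}

\begin{lemma} \label{separable}
	Suppose that for each $\epsilon > 0$ there is a $\sigma$-slicely constant mapping that assigns to every $f \in C(K)$ a norm-separable subspace $V(f) \subset C(K)$ with $\dist(f, V(f)) < \epsilon$. Then $C(K)$ has an equivalent $\tau_p$-lsc LUR norm.
\end{lemma}

\begin{proof}
	Fix a dense sequence $(h_{W,m})_m$ in each separable subspace $W$. The sets $D_m := \{f: \|f - h_{V(f),m}\| < \epsilon\}$ cover $C(K)$. Split each of them into countably many parts on which $V$ is slicely constant. Every point of such a part lies in a halfspace that meets the part in a set of diameter at most $2\epsilon$, so Theorem \ref{LUR_char} applies.
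\end{proof}

\section{Fedorchuk compacta and LUR renormability} \label{sect_main}

We can now prove the renorming criterion.

\begin{theorem} \label{criterion}
	If a compact space $K$ has property \textup{(I)}, then $C(K)$ has an equivalent $\tau_p$-lsc LUR norm.
\end{theorem}

\begin{proof}
	We use the notation of Section \ref{constr}. For $N \in \bigcup_n \cN_n$ the closure of $N$ is compact and misses the diagonal. Hence we can fix a finite set $E_N \subset C(K)$ such that every $(x,y) \in N$ satisfies $e(x) \neq e(y)$ for some $e \in E_N$.

	Let $\epsilon > 0$. For a finite set $G \subset C(K)$ and $f \in C(K)$ put
	\begin{align*}
		R_G &:= \{(x,y) \in K^2: e(x) = e(y) \text{ for all } e \in G\},\\
		B(f,G) &:= \{(x,y) \in R_G: f(x) - f(y) \geq \epsilon\}.
	\end{align*}
	The set $B(f,G)$ is compact and disjoint from $\Delta_K$. Our aim is to enlarge $G$ step by step, in a $\sigma$-slicely constant way, until this set becomes empty.

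	If $B(f,G) = \emptyset$, let $M(f,G) := \emptyset$. Otherwise, writing $B = B(f,G)$, let
	\begin{equation*}
		M(f,G) := \{N \in \cN_{n(B)}: \; N \cap B \cap Q(B) \neq \emptyset\}.
	\end{equation*}

	\begin{claim} \label{claim_step}
		For each finite $G$, the mapping $f \mapsto M(f,G)$ is $\sigma$-slicely constant on $C(K)$ and its values are finite sets.
	\end{claim}

	\begin{proof}
		By Lemma \ref{selection}\ref{sel_a}, it is enough to consider the set $D$ of those $f$ for which $B = B(f,G)$ is nonempty and $(n(B), Q(B))$ has a fixed value $(n,Q)$. Put $L := Q \cap R_G$. This is a compact subset of $F_n$ that does not depend on $f \in D$. For each $N \in \cN_n$ meeting $L$, define
		\begin{equation*}
			p_N(g) := \sup\{g(x) - g(y): (x,y) \in N \cap L\}, \qquad g \in C(K).
		\end{equation*}

		Let $f \in D$. By Lemma \ref{selection}\ref{sel_b}, we have $f(x) - f(y) < \epsilon$ on the compact set $L \cap C_n$. So for some $\eta > 0$ the compact set
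		\begin{equation*}
			L' := \{(x,y) \in L: f(x) - f(y) \geq \epsilon - \eta\}
		\end{equation*}
		misses $C_n$. It is therefore covered by the members of $\cN_n$, which are disjoint and relatively open in $F_n$. Consequently $L'$ meets only finitely many $N \in \cN_n$, and each $L' \cap N$ is compact. Thus $p_N(f) > \epsilon - \eta$ for only finitely many $N$, and for these the supremum defining $p_N(f)$ is attained. It follows that $M(f,G) = \{N: p_N(f) \geq \epsilon\}$ and that this set is finite. Lemma \ref{finite_sets} now applies.
	\end{proof}

	Define finite subsets of $C(K)$ recursively by
	\begin{equation*}
		G_0(f) := \emptyset, \qquad G_{j+1}(f) := G_j(f) \cup \bigcup \{E_N: N \in M(f, G_j(f))\}.
	\end{equation*}
	Suppose that $G_j$ is $\sigma$-slicely constant. On each of its level sets, $G_{j+1}$ is $\sigma$-slicely constant by Claim \ref{claim_step}. By Lemma \ref{composition}, $G_{j+1}$ is then $\sigma$-slicely constant on $C(K)$. By induction, this holds for every $j$.

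	\begin{claim} \label{claim_stop}
		For every $f \in C(K)$ there is $j$ with $B(f, G_j(f)) = \emptyset$.
	\end{claim}

	\begin{proof}
		Assume that all the sets $B_j := B(f, G_j(f))$ are nonempty. They decrease, so their intersection $B$ is nonempty. By Lemma \ref{selection}\ref{sel_b}, every pair in $B_j \cap Q(B_j)$ lies in some $N \in M(f, G_j(f))$, and its coordinates are separated by a function from $E_N \subset G_{j+1}(f)$. Hence $B_{j+1} \cap Q(B_j) = \emptyset$ for all $j$. But for large $j$ we have $Q(B_j) = Q(B)$ by Lemma \ref{selection}\ref{sel_c}, and then $B_{j+1} \cap Q(B_j)$ contains the nonempty set $B \cap Q(B)$, a contradiction.
	\end{proof}

	Let $j(f)$ be the least index given by Claim \ref{claim_stop}, and put $G(f) := G_{j(f)}(f)$. Splitting $C(K)$ according to the value of $j(f)$, we see that $f \mapsto G(f)$ is $\sigma$-slicely constant.

	For finite $G \subset C(K)$, let $K_G$ be the image of $K$ under the mapping $x \mapsto (e(x))_{e \in G}$ into $\R^G$. It is metrizable, so $C(K_G)$ is a separable subspace of $C(K)$. As $B(f, G(f)) = \emptyset$, the oscillation of $f$ on each fiber of $K \to K_{G(f)}$ is at most $\epsilon$. Proposition \ref{distance} gives $\dist(f, C(K_{G(f)})) \leq \epsilon/2$, and Lemma \ref{separable} completes the proof.
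\end{proof}

Combining this with Propositions \ref{descr} and \ref{stability}, we obtain our main result.

\begin{theorem} \label{main_thm}
	Let $X$ be the limit of an F-system of countable length whose fibers are descriptive or, more generally, have property \textup{(I)}. Then $C(X)$ has an equivalent $\tau_p$-lsc LUR norm. In particular, this holds for every Fedorchuk compact $X$ of countable spectral height.
\end{theorem}

The bound on the length is optimal. Indeed, $[0,1]^{\omega_1}_{lex}$ is the limit of an F-system of length $\omega_1$ with metrizable fibers, and $C([0,1]^{\omega_1}_{lex})$ is not LUR renormable by \cite{hjnr00}.

We also obtain the answer to both forms of the question in \cite[Section 2]{haydon08}. Recall that a dual norm is \emph{weak$^*$ LUR} if $x_n^* \to x^*$ weak$^*$ whenever $\|x_n^*\| = \|x^*\| = 1$ and $\|x_n^* + x^*\| \to 2$.

\begin{corollary}
	For every descriptive compact $K$, the space $C(K)$ has an equivalent $\tau_p$-lsc LUR norm. Every Banach space $E$ whose dual norm is weak$^*$ LUR has an equivalent LUR norm.
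\end{corollary}

\begin{proof}
	The first statement follows from Proposition \ref{descr} and Theorem \ref{criterion}. If the dual norm is weak$^*$ LUR, then $(B_{E^*}, w^*)$ is descriptive by a theorem of Raja \cite{raja03}, and $E$ embeds isometrically in $C(B_{E^*})$.
\end{proof}

\section{A system with LUR renormable fibers} \label{sect_example}

By Theorem \ref{one_step}, the existence of a $\tau_p$-lsc LUR norm passes from the fibers to the limit for F-systems of finite length. We now show that this fails at the first infinite length.

\begin{theorem} \label{example}
	There is an F-decomposable system $\{X_n, \pi^m_n, n, m \in \omega\}$ with a scattered limit $X$ such that:
	\begin{enumerate}[(1)]
		\item $C(F)$ has an equivalent $\tau_p$-lsc LUR norm for every fiber $F$, and so does every $C(X_n)$; \label{ex1}
		\item $(C(X), \tau_p)$ has a countable cover by sets of small local diameter; \label{ex2}
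		\item $C(X)$ has no equivalent Kadec--Klee norm, and hence no equivalent Kadec or LUR norm. \label{ex3}
	\end{enumerate}
\end{theorem}

\subsection{Construction}

Let $\N = \{0, 1, \dots\}$. Let $T$ be the set of all sequences $t: \alpha \to \N \times \{0,1,2\}$, $\alpha < \omega_1$, whose terms have pairwise distinct first coordinates, and for which the set $R(t)$ of these first coordinates has infinite complement in $\N$. Ordered by extension $\preceq$, this is a tree. It is a three-colored version of the tree of injective sequences with co-infinite range, known from \cite{haydon_trees}.

The immediate successors of $t$ are the nodes $t_{ik} := t^\frown(i,k)$ with $i \notin R(t)$ and $k \in \{0,1,2\}$. A \emph{limit node} is one whose length is a nonzero limit ordinal. The \emph{cone} of $t$ is the set $\{u: u \succeq t\}$, and $c_t \in \R^T$ denotes its indicator function. For $k \in \{0,1,2\}$ and $j \in \N \cup \{\infty\}$ put
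\begin{equation*}
	z_{t,k,j} := \sum_{i < j, \; i \notin R(t)} \Big(c_{t_{ik}} - \frac12 \sum_{l \neq k} c_{t_{il}}\Big) \in \R^T.
\end{equation*}
Let $Z_t$ consist of the nonzero vectors $z_{t,k,j}$, together with $c_t$ if $t$ is a limit node. Since $z_{t,k,j} \to z_{t,k,\infty}$ pointwise, $Z_t \cup \{0\}$ is a countable compact set. Each $z \in Z_t$ takes values in $\{0, 1, -\frac12\}$ and attains the value $1$. It vanishes outside the cone of $t$ and is constant on each cone of an immediate successor of $t$. We define
\begin{equation*}
	Z := \bigcup_{t \in T} Z_t, \qquad X := \{0\} \cup \bigcup_{n \in \N} \left(-\tfrac12\right)^n Z \subset [-1,1]^T,
\end{equation*}
with the pointwise topology. Every $y \in X$ satisfies
\begin{equation} \label{mean}
	y(t_{i0}) + y(t_{i1}) + y(t_{i2}) = 3y(t) \qquad (t \in T, \; i \notin R(t)).
\end{equation}
Indeed, let $y \in Z_s$. If $s \prec t$, the four values are equal. If $s = t$, the identity is clear from the definitions. In all other cases the four values are $0$.

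\begin{lemma}
	The space $X$ is compact and scattered. For $u \in T$ and $r \neq 0$, the set $\{y \in X: y(u) = r\}$ is countable and clopen.
\end{lemma}

\begin{proof}
	All coordinates lie in the compact set $\{0\} \cup \{(-\frac12)^n: n \in \N\}$, whose nonzero points are isolated. Hence $\{y \in X: y(u) = r\}$ is clopen. It is countable because it is contained in $\bigcup_{t \preceq u} (rZ_t \cup (-2r)Z_t)$.

	Let a net $(y_\iota)$ in $X$ converge to $y \in [-1,1]^T$, and suppose that $y(u) = r \neq 0$. Passing to a subnet, we may assume that $y_\iota(u) = r$, that $y_\iota \in (-\frac12)^n Z_{t_\iota}$ with $n$ fixed and $t_\iota \preceq u$, and that the lengths of the $t_\iota$ converge to the length of some $t \preceq u$. If $t_\iota = t$ along a subnet, then $y \in (-\frac12)^n Z_t$. Otherwise $t$ is a limit node and eventually $t_\iota \prec t$. In that case $y_\iota$ is eventually equal to $r$ on the whole cone of $t$. If $v$ is outside this cone, then eventually $v \not\succeq t_\iota$, and so $y_\iota(v) = 0$. Hence $y = r c_t \in X$.

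	Thus $X$ is compact. Every nonzero point has a countable neighborhood, so $X$ is scattered.
\end{proof}

The sets $Y_n := (-\frac12)^n X = \{y \in X: \|y\|_\infty \leq 2^{-n}\}$ are closed and decrease from $Y_0 = X$ to $\{0\}$. Let $X_n := X / Y_n$ be the compact space obtained by collapsing $Y_n$ to a point, and let $\pi^m_n: X_m \to X_n$ be the natural mappings. Then $X_0$ is a point and $X$ is the limit of this system. Each $\pi^m_n$ has at most one nontrivial fiber, so it is fully closed. The nontrivial fiber of $\pi^{n+1}_n$ is $Y_n / Y_{n+1}$. By scaling, it is homeomorphic to $X_1$, the one-point compactification of $Z = X \setminus Y_1$.

\subsection{The fibers}

\begin{proposition} \label{fiber}
	The space $C(X_1)$ has an equivalent $\tau_p$-lsc LUR norm.
\end{proposition}

\begin{proof}
	We identify $C(X_1)$ with the functions in $C(X)$ that are constant on $Y_1$, and $C_0(Z)$ with those that vanish there. For $u \in T$ the set $A_u := \{y \in X: y(u) = 1\}$ is a countable compact open subset of $Z$. Let $\chi_u \in C_0(Z)$ be its indicator function.

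	An element of $Z$ is determined by the nonempty set on which it equals $1$, so the functions $\chi_u$ separate the points of $X_1$. They are also closed under products. Indeed, if $u \preceq v$, then $A_u \subset A_v$. If $u$ and $v$ extend distinct nodes $t_{ik}$ and $t_{i'k'}$ with $i \leq i'$, then $A_u \cap A_v$ equals $A_t$ when $k \neq k'$ and $A_{t_{i'k}}$ when $k = k'$. By the Stone--Weierstrass theorem, the linear span of the $\chi_u$ is dense in $C_0(Z)$.

	To every node $s$ other than the root we attach a functional $\lambda_s$ of norm at most $4$ on $C_0(Z)$:
	\begin{align*}
		\lambda_s(f) &:= f(z_{t,k,i+1}) - f(z_{t,k,i}) && \text{if } s = t_{ik},\\
		\lambda_s(f) &:= f(c_s) - \sum_{k=0}^2 f(z_{s,k,\infty}) && \text{if $s$ is a limit node}.
	\end{align*}
	In the first case $\lambda_s(\chi_u)$ is $1$ for $u \succeq s$ and $0$ otherwise. In the second case it is $1$ for $u = s$ and $0$ otherwise. Let $T_m$ consist of all limit nodes and all nodes $t_{ik}$ with $i < m$. The first coordinates of the terms of $u$ are distinct, so $\lambda_s(\chi_u) \neq 0$ for at most $m+1$ nodes $s \in T_m$. By density,
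	\begin{equation} \label{c0}
		(\lambda_s(f))_{s \in T_m} \in c_0(T_m) \qquad (f \in C_0(Z), \; m \geq 1).
	\end{equation}

	Next we show that for $f \in C_0(Z)$,
	\begin{equation} \label{support}
		\{z \in Z: f(z) \neq 0\} \subset \bigcup \{A_s: \lambda_s(f) \neq 0\}.
	\end{equation}
	We have $f(z_{t,k,j}) = \sum_{i < j, \, i \notin R(t)} \lambda_{t_{ik}}(f)$, using continuity when $j = \infty$, and $z_{t,k,j} \in A_{t_{ik}}$ for each $i$ in this sum. This settles the points $z_{t,k,j}$. Now let $t$ be a limit node with $f(c_t) \neq 0$. Either $\lambda_t(f) \neq 0$, or some $f(z_{t,k,\infty})$ is nonzero, in which case some $\lambda_{t_{ik}}(f)$ is nonzero. Since $c_t \in A_t \subset A_{t_{ik}}$, this proves (\ref{support}).

	For $f \in C(X_1)$ write $f_0 := f - f(0) \in C_0(Z)$, and for $m \geq 1$ put
	\begin{equation*}
		U_m(f) := \bigcup \{A_s: \; s \in T_m, \; |\lambda_s(f_0)| \geq 1/m\}.
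	\end{equation*}
	By (\ref{c0}) this is a countable compact open set, and by Lemma \ref{finite_sets} each mapping $U_m$ is $\sigma$-slicely constant. Let $\epsilon > 0$. The sets $U_m(f)$ increase with $m$, so by (\ref{support}) and compactness there is a least $m = m(f)$ with $\{|f_0| \geq \epsilon\} \subset U_m(f)$. Let $V(f)$ be the separable space of all functions in $C(X_1)$ that are constant outside $U_{m(f)}(f)$. Then $V$ is $\sigma$-slicely constant and $\dist(f, V(f)) < \epsilon$, so Lemma \ref{separable} applies.
\end{proof}

\subsection{The limit}

The next lemma is a form of the usual diagonal argument showing that trees of this kind are not countable unions of antichains.

\begin{lemma} \label{baire}
	If $T = \bigcup_{n \in \N} \Gamma_n$, then there are $n$ and $t \in \Gamma_n$ such that, for infinitely many $i \notin R(t)$, each of $t_{i0}, t_{i1}, t_{i2}$ has a proper extension in $\Gamma_n$.
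\end{lemma}

\begin{proof}
	For $s \in T$ and a finite set $J \subset \N \setminus R(s)$, let $[s,J] := \{u \succeq s: R(u) \cap J = \emptyset\}$. We claim that there are $n$, $s$ and $J$ such that $\Gamma_n$ meets $[u,J]$ for every $u \in [s,J]$.

	Assume not. Starting from the root $s_0$ and $J_0 = \emptyset$, choose $s_{n+1} \in [s_n, J_n]$ with $\Gamma_n \cap [s_{n+1}, J_n] = \emptyset$, and obtain $J_{n+1}$ by adding to $J_n$ one new integer outside $R(s_{n+1})$. The first coordinates of the union $s_\infty$ of the $s_n$ avoid the infinite set $\bigcup_n J_n$. Hence $s_\infty \in T$ and $s_\infty \in [s_{n+1}, J_n]$ for all $n$. So $s_\infty$ belongs to no $\Gamma_n$, a contradiction.

	Now take $t \in \Gamma_n \cap [s,J]$. If $i \notin R(t) \cup J$, then each $t_{ik}$ has an immediate successor in $[s,J]$, and that successor has an extension in $\Gamma_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
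	Part \ref{ex1} follows from Proposition \ref{fiber} and, by induction on $n$, from Theorem \ref{one_step}.

	For \ref{ex2}, let $\epsilon > 0$ and $\psi(r) := \operatorname{sign}(r) \max\{|r| - \epsilon, 0\}$. The mapping $\Theta f := \psi \circ (f - f(0))$ is $\tau_p$-continuous on $C(X)$, and $\|f - f(0) - \Theta f\| \leq \epsilon$. Since $\Theta f$ vanishes on a neighborhood of $0$, it vanishes on some $Y_n$ and so belongs to $C(X_n)$. By \ref{ex1} and Theorem \ref{LUR_char}, we can write $C(X_n) = \bigcup_m E_{n,m}$ so that each point of $E_{n,m}$ has a relative $\tau_p$-neighborhood in $E_{n,m}$ of diameter less than $\epsilon$. The sets $\Theta^{-1}(E_{n,m})$ cover $C(X)$. A point $f$ of such a set has a relative $\tau_p$-neighborhood whose elements $g$ satisfy $\|\Theta g - \Theta f\| < \epsilon$ and $|g(0) - f(0)| < \epsilon$, and hence $\|g - f\| < 4\epsilon$. This proves \ref{ex2}.

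	For \ref{ex3}, let $e_u \in C(X)$ be the coordinate function $e_u(y) := y(u)$. If $s \prec u$, then $1 \leq \|e_u - e_s\| \leq 2$, the lower bound being seen at a suitable point $z_{s,k,\infty}$. Moreover, if $y(u) \neq y(s)$, then $y$ is a nonzero multiple of an element of some $Z_v$ with $s \preceq v \preceq u$, and so $y$ vanishes outside the cone of $s$. Consequently, if $s$ and $s'$ are incomparable, $u \succ s$ and $u' \succ s'$, then $e_u - e_s$ and $e_{u'} - e_{s'}$ are never nonzero at the same point.

	For $t \in T$ and $i \notin R(t)$, let $W_{t,i}$ be the set of all functions
	\begin{equation*}
		g = \tfrac13 (e_{u_0} + e_{u_1} + e_{u_2}), \qquad u_k \succ t_{ik}.
	\end{equation*}
	By (\ref{mean}), we have $g - e_t = \frac13 \sum_k (e_{u_k} - e_{t_{ik}})$. The preceding observations therefore give $\|g - e_t\| \geq \frac13$. They also show that if $g_m \in W_{t,i_m}$ and $i_m \to \infty$, then the bounded sequence $(g_m)$ converges to $e_t$ pointwise, and hence weakly.

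	Suppose that $\|\cdot\|'$ is an equivalent Kadec--Klee norm on $C(X)$. Then for every $t$ there is an integer $m = m(t) \geq 1$ such that
	\begin{equation} \label{gap}
		\|g\|' > \|e_t\|' + \frac1m \qquad \text{whenever } i \geq m, \; i \notin R(t) \text{ and } g \in W_{t,i}.
	\end{equation}
	Otherwise we could find $i_m \geq m$ and $g_m \in W_{t,i_m}$ with $\|g_m\|' \leq \|e_t\|' + 1/m$. These functions converge weakly to $e_t$, so $\|g_m\|' \to \|e_t\|'$ by the weak lower semicontinuity of the norm. They would then converge to $e_t$ in norm, which is impossible.

	Partition $T$ into countably many classes according to $m(t)$ and the integer part of $m(t)\|e_t\|'$. Lemma \ref{baire} provides a node $t$, an integer $i \geq m(t)$ outside $R(t)$, and nodes $u_k \succ t_{ik}$, $k = 0,1,2$, in the same class as $t$. Then $\|e_{u_k}\|' < \|e_t\|' + 1/m(t)$ for each $k$. By the triangle inequality, the average of the $e_{u_k}$ is an element of $W_{t,i}$ that violates (\ref{gap}).
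\end{proof}

\begin{remark}
	By Theorems \ref{main_thm} and \ref{example}, the space $X_1$ does not have property (I), although $C(X_1)$ has a $\tau_p$-lsc LUR norm. Thus (I) is sufficient but not necessary for the renorming.
\end{remark}

\end{document}
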